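\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{typearea}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{fact}[definition]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand*{\Pd}{\mathsf{P}}
\newcommand*{\Pt}{\widetilde{\mathsf{P}}}
\DeclareMathOperator*{\E}{E}
\newcommand*{\Et}{\mathop{\widetilde{\mathrm{E}}}\nolimits}
\newcommand*{\MI}{\mathrm{I}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\cJ}{\mathcal{J}}
\newcommand*{\cR}{\mathcal{R}}
\newcommand*{\cS}{\mathcal{S}}
\newcommand*{\cX}{\mathcal{X}}
\newcommand*{\cY}{\mathcal{Y}}
\newcommand*{\mkG}{\mathfrak{G}}
\newcommand*{\Vbar}{\overline{V}}
\newcommand*{\Xbar}{\overline{X}}
\newcommand*{\Ybar}{\overline{Y}}

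\title{Parallel Repetition:\\ The Quadratic Bound for General Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
  In a two-player game, a referee draws a pair of questions and hands
  one to Alice and the other to Bob. The players answer separately,
  and a predicate of the questions and answers decides whether they
  win.

  Suppose that the best strategy wins with probability $1-\eps$ and
  that each player has at most $s$ possible answers. Holenstein (Theory
  of Computing 5, 2009), building on work of Raz, proved that $n$
  parallel copies are all won with probability at most
  $\exp(-\Omega(\eps^3 n/\log s))$, and left open whether the exponent
  $3$ can be lowered.

  We prove the bound $\exp(-\Omega(\eps^2 n/\log s))$ for every game.
  By Raz's counterexample to strong parallel repetition, the exponent
  $2$ is optimal. Quadratic bounds were previously known for
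  special classes, such as projection games and free games.
\end{abstract}

\section{Introduction}

Two-prover interactive proofs \cite{BGKW88} lead to the question of how
fast the value of a game falls when many copies are played at once. Raz
\cite{Raz98} proved that the decay is exponential. For a game of value
$1-\eps$ with answer sets $\cA$ and $\cB$, Holenstein \cite{Hol09}
bounded the value of $n$ copies by
\begin{align}\label{eq:hol}
  \Bigl(1-\frac{\eps^3}{6000}\Bigr)^{n/\log_2(|\cA||\cB|)},
\end{align}
and raised the question of whether the cube is necessary. We show that
it is not.

\paragraph{Related Work}
Raz \cite{Raz11} showed that the odd cycle game decays no faster than
$\exp(-O(\eps^2n))$. This placed the correct exponent for general games
between $2$ and $3$. Exponent $2$ was obtained for projection games by
Rao \cite{Rao11}, with no dependence on the answer sets (see also Dinur
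and Steurer \cite{DS14}). It was obtained for independent questions by
Barak et al.\ \cite{BRRRS09}, and for games on expanders, with a
constant depending on the expansion, by Raz and Rosen \cite{RR12}.

Braverman and Garg \cite{BG15} improved the bound for general games of
small value. For values near $1$ their method gives the cubic rate
again. In 2026, exponential decay was proved for entangled players by
OpenAI, and the cubic rate for such players by Song; see Jain
\cite{Jain26} for an account and another proof. Suruga \cite{Sur26}
allows the players to communicate and recovers the cubic rate when they
do not. To our knowledge, \eqref{eq:hol} has remained the best order of
dependence on $\eps$ for general classical games.

The factor $\log(|\cA||\cB|)$ is necessary up to a doubly logarithmic
factor, by Feige and Verbitsky \cite{FV02}. Parnafes, Raz, and
Wigderson \cite{PRW97} replace it by a parameter of the predicate. In
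particular, their work already shows that only the smaller answer set
matters.

\paragraph{Contributions of this paper}
Theorem~\ref{thm:main} replaces $\eps^3$ by $\eps^2$ for all games, with
no logarithmic loss in $\eps$. For any fixed number of answers this
determines the worst-case rate of decay up to a constant factor
(Appendix~\ref{app:tight}).

From Raz and Holenstein we take the plan of conditioning on winning,
revealing one question in each coordinate, and embedding a single game
by correlated sampling. We add two things. First, the players sample in
several rounds, and Bob stops when he is unsure of the outcome. He then
answers using the rounds he has completed. Second, we prove an
inequality (Lemma~\ref{lem:sharing}) which bounds the undetected
sampling errors of all rounds together by what a single round could
cost.

Several ingredients have relatives elsewhere. The sampler modifies
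Holenstein's rejection sampler; earlier forms of correlated sampling
are due to Broder \cite{Bro97} and to Kleinberg and Tardos \cite{KT02}.
Working on doubling scales is the idea of chaining, which Asadi, Abbe,
and Verd\'u \cite{AAV18} combined with mutual information.
Lemma~\ref{lem:sharing} is modeled on the converse for degraded
broadcast channels \cite{Gal74}. Its proof uses the exponential
mechanism of McSherry and Talwar \cite{MT07}, and the principle that
differential privacy prevents overfitting \cite{DFHPRR15}. None of these
results is needed to follow the proof.

\section{Notation and Basic Facts}
\subsection{Probability Distributions}

Questions, answers, and all other data take values in finite sets.
From here on logarithms are natural, and $z_+:=\max(z,0)$. We write
$\Pd_X$ for the distribution of $X$, $H$ for entropy, $\MI$ for mutual
information, $D(p\|q)$ for relative entropy, and
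$\|p-q\|:=\frac12\sum_s|p(s)-q(s)|$.

We use the chain rule and data processing for relative entropy, as well
as Pinsker's inequality $\|p-q\|\le\sqrt{D(p\|q)/2}$ (see \cite{CT06}).
If $q$ is a product distribution, the marginals satisfy
$\sum_jD(p_j\|q_j)\le D(p\|q)$; we call this superadditivity. Finally,
Jensen's inequality gives, for every real function $f$,
\begin{align}\label{eq:dv}
  \E_p[f]\le D(p\|q)+\log\E_q[e^f],
  \qquad
  \E_p[f]+H(p)\le\log\sum_s e^{f(s)}.
\end{align}

The next quantity measures the difference between two distributions
after forgiving a relative error of $\eta$.

\begin{definition}[Excess]
  For nonnegative functions $p,q$ on the same set and $\eta>0$, let
  \begin{align*}
    \Delta_\eta(p,q):=\sum_s\bigl(|p(s)-q(s)|-\eta\,q(s)\bigr)_+ .
  \end{align*}
\end{definition}

\begin{fact}\label{fact:excess}
  Let $0<\eta\le\frac14$.
  \begin{enumerate}
  \item Nonnegative functions $a,b,c$ satisfy
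    $\Delta_{4\eta}(a,b)\le2\Delta_\eta(c,a)+2\Delta_\eta(c,b)$.
  \item Distributions $p,q$ and numbers $\alpha,\beta\ge0$ satisfy
    $\alpha\,\Delta_{4\eta}(p,q)\le3\Delta_\eta(\alpha p,\beta q)$.
  \end{enumerate}
\end{fact}
\begin{proof}
  For the first part, let $r:=(|c-a|-\eta a)_++(|c-b|-\eta b)_+$.
  Pointwise we have $|a-b|\le r+\eta(a+b)\le r+2\eta b+\eta|a-b|$, and
  hence $|a-b|\le 2r+4\eta b$.

  For the second part, let $r:=(|\alpha p-\beta q|-\eta\beta q)_+$ and
  $\bar r:=\sum_sr(s)$. Then $|\alpha-\beta|\le\eta\beta+\bar r$, so
  $\beta\le2\alpha+2\bar r$. Pointwise,
  \begin{align*}
    \alpha|p-q|\le|\alpha p-\beta q|+|\alpha-\beta|q
    \le r+\bar rq+2\eta\beta q
    \le r+2\bar rq+4\eta\alpha q.
  \end{align*}
  Subtract $4\eta\alpha q$, take positive parts, and sum.
\end{proof}

\subsection{Games}

\begin{definition}
  A \emph{game} $\mkG=(\mu,Q)$ consists of a distribution $\mu$ on
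  $\cX\times\cY$ and a predicate $Q$ on
  $\cX\times\cY\times\cA\times\cB$. Its \emph{value} $v(\mkG)$ is the
  largest probability of $Q(X,Y,h_a(X),h_b(Y))$, for $(X,Y)\sim\mu$,
  over all functions $h_a:\cX\to\cA$ and $h_b:\cY\to\cB$.

  In the \emph{repeated game} $\mkG^n$, the pairs $(X_i,Y_i)$ are $n$
  independent samples from $\mu$. The answers are $A^n=h_a(X^n)$ and
  $B^n=h_b(Y^n)$. We write $W_i$ for the event $Q(X_i,Y_i,A_i,B_i)$,
  and the players win if $W:=W_1\land\dots\land W_n$ occurs.
\end{definition}

Shared or private randomness does not raise the value, since it can be
fixed by averaging. We denote the two conditional distributions of
$\mu$ by $\mu(y|x)$ and $\mu(x|y)$.

\begin{theorem}[Quadratic Parallel Repetition Theorem]\label{thm:main}
  There is an absolute constant $c>0$ such that every game $\mkG$ with
  $|\cA|,|\cB|\ge2$ and value $v$ satisfies, for all $n\ge1$,
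  \begin{align*}
    v(\mkG^n)\le
    \exp\Bigl(-\frac{c\,(1-v)^2\,n}{\log\min(|\cA|,|\cB|)}\Bigr).
  \end{align*}
\end{theorem}

If one player has a single answer, then $v(\mkG^n)=v^n$, so nothing is
lost by excluding this case. We make no attempt to optimize $c$. The
value our proof gives is far smaller than the constant in
\eqref{eq:hol}, so the gain is in the order of magnitude as $v\to1$.

\section{Proof Sketch}

This section is only a guide, and it suppresses constants. Let
$v(\mkG)=1-\eps$ and $\ell=\log|\cA|$, and fix a strategy for $\mkG^n$
that wins with probability $e^{-K}$. We build from it a strategy for
$\mkG$ that loses with probability about $\sqrt{K\ell/n}$. This forces
$K\gtrsim\eps^2n/\ell$.

\paragraph{Where the cube comes from}
Alice plants her question in a random coordinate $J$ and completes it
to a tuple $X^n$, distributed as if $W$ had occurred. Suppose that Bob
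knows the usual dependency-breaking data, together with Alice's answers
in $m$ random coordinates. He can then complete his own question to a
tuple that wins those $m$ coordinates. Such a tuple loses coordinate
$J$ with probability about $K/m$. On the other hand, the $m$ answers
carry up to $m\ell$ units of information, so correlated sampling of
them fails with probability about $\sqrt{m\ell/n}$. Making both terms
smaller than $\eps$ requires $K\lesssim\eps^3n/\ell$.

\paragraph{Stopping early}
This accounting treats each sampling failure as a lost game. But if Bob
notices that a failure is likely, he can use fewer answers instead. We
therefore sample in rounds $t=0,\dots,T$. After round $t$, the players
hold $m_t\approx2^tK$ answers. Bob abstains in round $t$ if the random
number deciding that round is within a relative distance
$\theta_t=2^t\theta$ of his threshold. Here $\theta\approx\eps$ and
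$\theta_T\approx1$.

Abstaining in round $t$ has probability about $\theta_t$, and it leads
to a loss with probability about $K/m_t$. The product is about
$\theta$. A telescoping argument shows that even the sum of these
products over all rounds is $O(\theta)$ (Lemma~\ref{lem:bob}).

\paragraph{Undetected errors}
Bob accepts a wrong sample only where his probabilities and Alice's
differ by a relative amount exceeding $\theta_t$. This is a
second-order event. In round $t$ its probability is about
$m_t\ell/(n\theta_t)\approx K\ell/(n\theta)$. Summing over the rounds
would cost a factor $T\approx\log(1/\eps)$.
Lemma~\ref{lem:sharing} removes this factor, by showing that the rounds
have to share the $\ell$ units of information in an answer. The total
loss is then about $\theta+K\ell/(n\theta)$, as required.

\section{Conditioned Distributions}

The goal of this section is Lemma~\ref{lem:sharing}. We prepare for it
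with an estimate on exponential weights.

Fix a finite set $\cR$ and a product distribution
$\nu=\prod_{j\in\cJ}\nu_j$ on tuples $u=(u_j)_{j\in\cJ}$. A
\emph{score} is a real function of the form
\begin{align*}
  F(\rho,u)=F_*(\rho)+\sum_{j\in\cJ}F_j(\rho,u_j),\qquad\rho\in\cR,
\end{align*}
and we write $Z_F(u):=\sum_\rho e^{F(\rho,u)}$. For $\beta\ge0$ let
\begin{align*}
  \psi_\beta(z):=e^z-1-z+(e^{4\beta}-1)\,|e^z-1|.
\end{align*}
The next lemma says that new terms can be added to a score without
increasing $Z_F$ on average, provided we subtract their mean and a
second-order penalty.

\begin{lemma}\label{lem:bounded}
  Let $F$ be a score with $|F_j|\le\beta$ for all $j\in\cJ$, and let
  $g(\rho,u)=\sum_jg_j(\rho,u_j)$ be arbitrary. Put
  \begin{align*}
    \pi(\rho):=\sum_j\E_{u_j\sim\nu_j}\bigl[g_j+\psi_\beta(g_j)\bigr].
  \end{align*}
  Then $\E_{u\sim\nu}[Z_{F+g-\pi}(u)/Z_F(u)]\le1$.
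\end{lemma}
\begin{proof}
  Draw $(\rho,u)$ with probability $\nu(u)e^{F(\rho,u)}/Z_F(u)$. The
  quantity to be bounded is then $\E[e^{g-\pi}]$. Changing $u_j$
  changes each of $e^{F(\rho,u)}$ and $Z_F(u)$ by a factor of at most
  $e^{2\beta}$. So, given $\rho$ and all other coordinates, $u_j$ has a
  density in $[e^{-4\beta},e^{4\beta}]$ with respect to $\nu_j$. By
  averaging, the same is true given $\rho$ and the coordinates
  $u_{<j}$ that precede $j$ in a fixed order. Consequently
  \begin{align*}
    \E[e^{g_j}\mid\rho,u_{<j}]
    \le1+\E_{\nu_j}[e^{g_j}-1]+(e^{4\beta}-1)\E_{\nu_j}|e^{g_j}-1|
    \le\exp\Bigl(\E_{\nu_j}[g_j+\psi_\beta(g_j)]\Bigr).
  \end{align*}
  Applying this to one coordinate after another, starting with the
  last, gives $\E[e^g\mid\rho]\le e^{\pi(\rho)}$.
\end{proof}

In our application the terms $F_j$ are bounded only after we remove a
part independent of $\rho$ and a part that is rarely nonzero.

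\begin{corollary}\label{cor:perturb}
  Let $F$ be a score with
  $F_j(\rho,u_j)=c_j(u_j)+f_j(\rho,u_j)+w_j(\rho,u_j)$, where
  $|f_j|\le\beta$. Then the conclusion of Lemma~\ref{lem:bounded} holds
  for every $g=\sum_jg_j$, with
  \begin{align}\label{eq:penalty}
    \pi(\rho):=\sum_j\E_{u_j\sim\nu_j}\Bigl[g_j
      +\tfrac12\psi_\beta(2w_j+2g_j)+\tfrac12\psi_\beta(-2w_j)\Bigr].
  \end{align}
\end{corollary}
\begin{proof}
  The terms $c_j$ cancel in the ratio, so we may drop them. Let
  $f=\sum_jf_j$ and $w=\sum_jw_j$. Let $2\pi'$ and $2\pi''$ be the
  penalties that Lemma~\ref{lem:bounded} assigns to $-2w$ and to
  $2w+2g$. Then $\pi=\pi'+\pi''$. For fixed $u$, let
  $\langle\cdot\rangle$ denote the average over $\rho$ with weights
  proportional to $e^{F_*-\pi'+f}$. Jensen's inequality and
  $xy\le(x^2+y^2)/2$ give
  \begin{align*}
    \frac{Z_{F+g-\pi}}{Z_F}
    =\frac{\langle e^{w+g-\pi''}\rangle}{\langle e^{w+\pi'}\rangle}
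    \le\langle e^{w+g-\pi''}\rangle\langle e^{-w-\pi'}\rangle
    \le\tfrac12\langle e^{2w+2g-2\pi''}\rangle
      +\tfrac12\langle e^{-2w-2\pi'}\rangle.
  \end{align*}
  By Lemma~\ref{lem:bounded}, applied to the score $F_*-\pi'+f$, each
  of the last two averages has expectation at most $1$ over $u$.
\end{proof}

Now consider an observer who reads random entries of a tuple $A$ and
tries to learn about nearly independent variables $U_j$. Each time the
number of entries doubles, we double the relative change in the
distribution of $U_j$ that we are willing to ignore.

\begin{lemma}\label{lem:sharing}
  There is an absolute constant $C_0\ge1$ with the following property.
  Let $U=(U_j)_{j\in\cJ}$ and $A=(A_i)_{i\in\cS}\in\cA^\cS$ be jointly
  distributed. Let $\nu=\prod_j\nu_j$ satisfy
  $\kappa:=D(\Pd_U\|\nu)<\infty$. Let $L_1,L_2,\dots$ be uniform in
  $\cS$, independent of each other and of $(U,A)$. For an integer
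  $m_0\ge1$ put
  \begin{align*}
    m_t:=2^tm_0,\qquad R_t:=\bigl((L_r,A_{L_r})\bigr)_{1\le r\le m_t}.
  \end{align*}
  Then, for all $T\ge0$ and $0<\gamma\le2^{-T}$,
  \begin{align}\label{eq:sharing}
    \sum_{t=0}^T\sum_{j\in\cJ}
    \Delta_{2^t\gamma}\bigl(\Pd_{R_tU_j},\,\Pd_{R_t}\times\nu_j\bigr)
    \le C_0\,\frac{m_0\log|\cA|+\kappa}{\gamma}.
  \end{align}
\end{lemma}

The point is that the right side does not depend on $T$. In the proof,
each term on the left supplies a test that detects a correlation
between $R_t$ and $U_j$. We collect all these tests in a single score.
The expected score is large if the tests succeed, while
Corollary~\ref{cor:perturb} keeps $Z_F$ small.

\begin{proof}
  Let $\cR_t:=(\cS\times\cA)^{m_t}$, and write $R_{t+1}=(R_t,R'_t)$.
  The pairs $(R_t,U)$ and $(R_t',U)$ have the same distribution. Let
  $U'\sim\nu$ be independent of everything else.

  \medskip\noindent\emph{The tests.}
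  Let $\phi_{t,j}(\rho,u_j)$ be the sign of
  $\Pd_{R_tU_j}(\rho,u_j)-\Pd_{R_t}(\rho)\nu_j(u_j)$ if the absolute
  value of this difference exceeds
  $2^t\gamma\,\Pd_{R_t}(\rho)\nu_j(u_j)$, and let it be $0$ otherwise.
  Set
  \begin{align*}
    G_t:=\sum_j\E\bigl[\phi_{t,j}(R_t,U_j)-\phi_{t,j}(R_t,U'_j)\bigr],
    \qquad
    q_t:=\sum_j\Pr[\phi_{t,j}(R_t,U_j')\ne0].
  \end{align*}
  The left side of \eqref{eq:sharing} equals
  $\sum_t(G_t-2^t\gamma q_t)$.

  \medskip\noindent\emph{The scores.}
  Let $\sigma\in(0,1]$ be an absolute constant, to be fixed at the end,
  and put $\eta_s:=2^s\sigma\gamma\le1$ for $0\le s\le T$. We define
  scores $\hat F^{(s)}$ and $F^{(s)}$ on $\cR_s$ recursively. Start
  with $\hat F^{(0)}:=0$. For $s\ge1$, split $\rho$ into its halves
  $\rho^1,\rho^2$ and put
  \begin{align*}
    \hat F^{(s)}(\rho,u):=F^{(s-1)}(\rho^1,u)+F^{(s-1)}(\rho^2,u).
  \end{align*}
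  For $s\ge0$ put
  \begin{align}\label{eq:score}
    F^{(s)}(\rho,u):=\hat F^{(s)}(\rho,u)
      +\eta_s\sum_j\phi_{s,j}(\rho,u_j)
      +\log\sum_{\rho'\in\cR_s}\Pd_{R_s}(\rho')\,e^{-\pi_s(\rho,\rho')},
  \end{align}
  where $\pi_s$ is defined as follows.

  For $1\le d\le s$, cut $\rho\in\cR_s$ into $2^d$ consecutive blocks
  in $\cR_{s-d}$. Let $\bar\phi_{d,j}(\rho,u_j)$ be the average of
  $\phi_{s-d,j}(\cdot,u_j)$ over these blocks. Since
  $2^d\eta_{s-d}=\eta_s$, the term of $\hat F^{(s)}$ that depends on
  $u_j$ is $\eta_s\sum_{d=1}^s\bar\phi_{d,j}(\rho,u_j)$. We compare it
  with its value at a reference point $\rho'\in\cR_s$. Let
  \begin{align*}
    \delta_{d,j}:=\bar\phi_{d,j}(\rho,u_j)-\bar\phi_{d,j}(\rho',u_j)
    \in[-2,2],
  \end{align*}
  and write that term as $c_j+f_j+w_j$, where
  \begin{align*}
    c_j:=\eta_s\sum_{d=1}^s\bar\phi_{d,j}(\rho',u_j),\qquad
    f_j:=\eta_s\!\!\sum_{d:\,|\delta_{d,j}|\le2^{-d/4}}\!\!\delta_{d,j},
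    \qquad
    w_j:=\eta_s\!\!\sum_{d:\,|\delta_{d,j}|>2^{-d/4}}\!\!\delta_{d,j}.
  \end{align*}
  Here $c_j$ does not depend on $\rho$, and $|f_j|\le6\eta_s$ because
  $\sum_{d\ge1}2^{-d/4}<6$. We let $\pi_s(\cdot,\rho')$ be the penalty
  \eqref{eq:penalty} for this decomposition, with $\beta=6\eta_s$ and
  $g_j=\eta_s\phi_{s,j}$.

  \medskip\noindent\emph{The expected score is small.}
  By \eqref{eq:score},
  \begin{align*}
    Z_{F^{(s)}}=\sum_{\rho'}\Pd_{R_s}(\rho')\,
      Z_{\hat F^{(s)}+g-\pi_s(\cdot,\rho')}.
  \end{align*}
  Corollary~\ref{cor:perturb}, applied for each $\rho'$, gives
  $\E_\nu[Z_{F^{(s)}}/Z_{\hat F^{(s)}}]\le1$. By \eqref{eq:dv},
  \begin{align*}
    \E\log Z_{F^{(s)}}(U)\le\E\log Z_{\hat F^{(s)}}(U)+\kappa.
  \end{align*}
  Now $Z_{\hat F^{(0)}}=(|\cS||\cA|)^{m_0}$, and
  $Z_{\hat F^{(s)}}=(Z_{F^{(s-1)}})^2$ for $s\ge1$. It follows that
  \begin{align*}
    2^{-T}\E\log Z_{F^{(T)}}(U)\le m_0\log(|\cS||\cA|)+2\kappa.
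  \end{align*}
  The positions $L_r$ are independent of $U$, so
  $H(R_T|U)\ge m_T\log|\cS|$. The second inequality in \eqref{eq:dv},
  applied for each value of $U$, now yields
  \begin{align}\label{eq:upper}
    2^{-T}\E F^{(T)}(R_T,U)\le m_0\log|\cA|+2\kappa.
  \end{align}

  \medskip\noindent\emph{The penalties.}
  We claim that there is an absolute constant $C_1\ge1$, independent of
  $\sigma$, such that
  \begin{align}\label{eq:pen}
    \E\pi_s(R_s,R'_s)\le\eta_s\sum_j\E\phi_{s,j}(R_s,U'_j)
      +C_1\eta_s^2\sum_{d=0}^s4^{-d}q_{s-d}.
  \end{align}
  The first term comes from the $g_j$ in \eqref{eq:penalty}. To bound
  the rest, fix $j$ and evaluate everything at
  $(\rho,\rho',u_j)=(R_s,R_s',U_j')$. Let $N$ be the largest $d$ with
  $|\delta_{d,j}|>2^{-d/4}$, or $0$ if there is none. Then
  $|w_j|\le2N\eta_s$, so both arguments of $\psi_\beta$ in
  \eqref{eq:penalty} have absolute value at most $(4N+2)\eta_s$. Both
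  vanish if $N=0$ and $\phi_{s,j}=0$.

  For $\eta\le1$ and $|z|\le b\eta$, the exponential series gives
  \begin{align*}
    e^z-1-z\le e^b\eta^2,\qquad|e^z-1|\le e^b\eta,\qquad
    e^{24\eta}-1\le e^{24}\eta.
  \end{align*}
  Hence $\psi_{6\eta}(z)\le2e^{24+b}\eta^2$. The two $\psi_\beta$-terms
  in \eqref{eq:penalty} therefore add up to at most
  \begin{align}\label{eq:second}
    2e^{26}\eta_s^2\Bigl(\mathbf 1[\phi_{s,j}\ne0]
      +\sum_{d=1}^se^{4d}\,\mathbf 1\bigl[|\delta_{d,j}|>2^{-d/4}\bigr]\Bigr).
  \end{align}

  Given $A$ and $U_j'$, the blocks of $R_s$ and $R_s'$ are independent
  and identically distributed. Thus $2^d\delta_{d,j}$ is a sum of $2^d$
  independent, identically distributed variables of mean zero in
  $[-2,2]$, each the difference of two values of $\phi_{s-d,j}$. We
  apply Hoeffding's inequality in the form of Lemma~\ref{lem:tail}
  (Appendix~\ref{app:tail}), and then average over $A$ and $U_j'$. This
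  gives
  \begin{align*}
    \sum_j\Pr\bigl[|\delta_{d,j}|>2^{-d/4}\bigr]
    \le4\cdot2^d\exp\Bigl(-\frac{(2^{3d/4}-2)_+^2}{8\cdot2^d}\Bigr)q_{s-d}.
  \end{align*}
  The coefficient of $q_{s-d}$ decreases doubly exponentially in $d$,
  so it is at most an absolute constant times $e^{-4d}4^{-d}$. Together
  with \eqref{eq:second}, this proves \eqref{eq:pen}.

  \medskip\noindent\emph{The expected score is large.}
  Apply \eqref{eq:dv} to the distribution of $R_s'$ given $R_s$. This
  shows that the last term of \eqref{eq:score}, at $\rho=R_s$, has
  expectation at least $-\E\pi_s(R_s,R_s')-\MI(R_s;R_s')$. Unwinding
  the recursion and using \eqref{eq:pen}, we get
  \begin{align}\label{eq:lower}
    2^{-T}\E F^{(T)}(R_T,U)\ge\sum_{s=0}^T2^{-s}\Bigl(\eta_sG_s
      -C_1\eta_s^2\sum_{d=0}^s4^{-d}q_{s-d}-\MI(R_s;R_s')\Bigr).
  \end{align}
  Since $\MI(R_s;R_s')=2H(R_s)-H(R_{s+1})$, the mutual informations
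  telescope:
  \begin{align*}
    \sum_{s=0}^T2^{-s}\,\MI(R_s;R_s')=2H(R_0)-2^{-T}H(R_{T+1})
    \le2m_0\log|\cA|.
  \end{align*}
  Here we used $H(R_0)\le m_0\log(|\cS||\cA|)$ and
  $H(R_{T+1})\ge m_{T+1}\log|\cS|$. Moreover,
  \begin{align*}
    \sum_{s=0}^T2^{-s}\eta_s^2\sum_{d=0}^s4^{-d}q_{s-d}
    \le2\sigma^2\gamma^2\sum_{t=0}^T2^tq_t.
  \end{align*}
  Choose $\sigma:=1/(2C_1)$. Then \eqref{eq:upper} and \eqref{eq:lower}
  give
  \begin{align*}
    \sigma\gamma\sum_{t=0}^T(G_t-2^t\gamma q_t)\le3m_0\log|\cA|+2\kappa,
  \end{align*}
  which is \eqref{eq:sharing} with $C_0=6C_1$.
\end{proof}

\section{Partial Agreement by Local Computation}

We modify the rejection sampler of \cite{Hol09} by putting a margin
around Bob's acceptance threshold. The last property below is
important: abstention must not favor any particular output of Alice,
because that output may be one on which the players lose.

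\begin{lemma}\label{lem:abstain}
  Let $\cS$ be finite and $0<\theta\le1$. There is a procedure using
  shared randomness in which Alice, knowing a distribution $p$ on
  $\cS$, outputs an element of $\cS$, and Bob, knowing a distribution
  $q$, either outputs an element of $\cS$ or abstains. Alice's output
  has distribution $p$. Further, for each $p,q$ there is an event $\cF$
  such that:
  \begin{enumerate}
  \item $\Pr[\cF]\le\Delta_\theta(p,q)$.
  \item Outside $\cF$, Bob abstains or has the same output as Alice.
  \item For every $s\in\cS$,
    $\Pr[\lnot\cF\land\text{Bob abstains}\land\text{Alice outputs }s]
    \le4\theta p(s)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The players read a shared sequence of independent uniform points
  $(s,z)\in\cS\times[0,2]$. Alice stops at the first point with
  $z<p(s)$ and outputs $s$, which has distribution $p$. Bob stops at
  the first point with $z<(1+\theta)q(s)$. He outputs $s$ if
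  $z<(1-\theta)q(s)$, and abstains otherwise.

  Consider the first point at which at least one player stops. It is
  uniform in the region $z<\max(p(s),(1+\theta)q(s))$, whose total
  length is at least $1$. Let $\cF$ be the event that this point
  satisfies
  \begin{align*}
    (1+\theta)q(s)\le z<p(s)\qquad\text{or}\qquad p(s)\le z<(1-\theta)q(s).
  \end{align*}
  These intervals have total length $\Delta_\theta(p,q)$, which gives
  the first property. Outside $\cF$, Bob stops at this point. If he
  does not abstain, then $z<p(s)$, so Alice stops as well. This gives
  the second property.

  For the third, suppose that Bob abstains at this point. If Alice also
  stops there, then $z$ lies in $[(1-\theta)q(s),\,b)$, where
  $b:=\min(p(s),(1+\theta)q(s))$. This interval has length at most
  $b-\frac{1-\theta}{1+\theta}b\le2\theta p(s)$. The other possibility
  is that Alice continues. It has probability at most $2\theta$, and
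  her eventual output then has distribution $p$. Adding the two cases
  gives $4\theta p(s)$.
\end{proof}

We now iterate. Let $V_0,\dots,V_T$ be random variables such that each
$V_{t-1}$ is a function of $V_t$. Let them be jointly distributed with
$(X,Y)$ under a distribution $\Pt$, where $\Pt_{XY}$ is supported within
the support of $\mu$. Define three distributions on triples $(v,x,y)$:
\begin{align}\label{eq:abc}
  a_t:=\Pt_{V_tX}(v,x)\,\mu(y|x),\qquad
  b_t:=\Pt_{V_tY}(v,y)\,\mu(x|y),\qquad
  c_t:=\Pt_{V_tXY}(v,x,y).
\end{align}

\begin{corollary}\label{cor:rounds}
  Let $\theta_0,\dots,\theta_T\in(0,1]$. There is a procedure using
  shared randomness in which Alice, given $x$, outputs a value $\Vbar$
  of $V_T$. Bob, given $y$, outputs a depth $\tau\in\{-1,\dots,T\}$
  and, if $\tau\ge0$, a value of $V_\tau$. If $(x,y)$ is drawn with
  probability $\Pt_X(x)\mu(y|x)$, then $(\Vbar,x,y)$ has distribution
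  $a_T$, and there is an event $\cF$ such that:
  \begin{enumerate}
  \item $\Pr[\cF]\le6\sum_{t=0}^T\bigl(\Delta_{\theta_t/16}(c_t,a_t)
    +\Delta_{\theta_t/16}(c_t,b_t)\bigr)$.
  \item Outside $\cF$, if $\tau\ge0$, Bob holds the value of $V_\tau$
    determined by $\Vbar$.
  \item For $0\le t\le T$, we have
    $\Pr[\lnot\cF\land\tau=t-1\mid\Vbar,x,y]\le4\theta_t$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Let $V_{-1}$ be constant, and extend \eqref{eq:abc} to $t=-1$. In
  round $t$ the players run Lemma~\ref{lem:abstain} with margin
  $\theta_t$ and fresh randomness. Alice uses
  $p=\Pt_{V_t|V_{t-1},X=x}$ and Bob uses $q=\Pt_{V_t|V_{t-1},Y=y}$,
  each conditioning on his or her own previous output. Undefined
  conditional distributions are chosen arbitrarily. Bob quits at his
  first abstention, and $\tau$ is the last round he completed. Alice
  always completes all rounds, so after round $t$ her output and the
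  questions have distribution $a_t$.

  Let $\cE_t$ be the event that no round before $t$ had an abstention
  or an occurrence of the bad event of Lemma~\ref{lem:abstain}. On
  $\cE_t$ the players begin round $t$ with the same value $v'$ of
  $V_{t-1}$. Let $\cF_t$ be the event that $\cE_t$ holds and the bad
  event occurs in round $t$, and let $\cF:=\bigcup_t\cF_t$. The second
  property is immediate.

  Fix $(v',x,y)$ and put $\alpha:=a_{t-1}(v',x,y)$ and
  $\beta:=b_{t-1}(v',x,y)$. The probability of $\cE_t$ together with
  these values is at most $\alpha$. The functions $\alpha p$ and
  $\beta q$ are the restrictions of $a_t(\cdot,x,y)$ and
  $b_t(\cdot,x,y)$ to the values that extend $v'$. By both parts of
  Fact~\ref{fact:excess},
  \begin{align*}
    \Pr[\cF_t]\le\sum_{v',x,y}\alpha\,\Delta_{\theta_t}(p,q)
    \le3\Delta_{\theta_t/4}(a_t,b_t)
    \le6\Delta_{\theta_t/16}(c_t,a_t)+6\Delta_{\theta_t/16}(c_t,b_t).
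  \end{align*}
  This proves the first property.

  Finally, let $v$ extend $v'$. By Lemma~\ref{lem:abstain}, the
  probability that $\cE_t\land\lnot\cF_t$ holds, Bob abstains in round
  $t$, and Alice's output and the questions are $(v,x,y)$, is at most
  $4\theta_t\alpha p(v)=4\theta_ta_t(v,x,y)$. Her later outputs depend
  only on $(v,x)$ and fresh randomness. The third property follows.
\end{proof}

\section{Embeddings for Games}

Throughout this section, $|\cA|\ge2$ and $\ell:=\log|\cA|$. Let $n=2k$,
and fix a strategy $(h_a,h_b)$ for $\mkG^n$ with $\Pr[W]>0$. Fix also an
integer $K\ge1$ with $K\ge\log(1/\Pr[W])$, and a number $\theta\le1$
with $\theta\ge4K/k$. Let $T$ be the largest integer with
$2^T\theta\le1$, and put
\begin{align*}
  \theta_t:=2^t\theta,\qquad m_t:=2^{t+1}K.
\end{align*}
Then $\frac12<\theta_T\le1$ and $m_T\le2K/\theta\le k/2$.

Independently of the questions, choose a uniform $k$-element set
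$S\subseteq\{1,\dots,n\}$ and independent uniform bits $D_1,\dots,D_n$.
Given $S$, choose independently a uniform index $J\notin S$ and uniform
indices $L_1,L_2,\ldots\in S$. Let
\begin{align*}
  (\Omega_i,U_i):=\begin{cases}
    \bigl((0,X_i),\,Y_i\bigr)&\text{if $D_i=0$,}\\
    \bigl((1,Y_i),\,X_i\bigr)&\text{if $D_i=1$.}
  \end{cases}
\end{align*}
Thus $\Omega_i$ reveals one question of coordinate $i$, and $U_i$ is the
other. Define
\begin{align*}
  \Omega&:=\bigl(S,\;(X_i,Y_i)_{i\in S},\;(\Omega_i)_{i\notin S}\bigr),\\
  \Omega^-&:=\bigl(S,\;J,\;(X_i,Y_i)_{i\in S},\;
    (\Omega_i)_{i\notin S\cup\{J\}}\bigr),\\
  R_t&:=\bigl((L_r,A_{L_r})\bigr)_{1\le r\le m_t},\qquad
  V_t:=(\Omega^-,R_t).
\end{align*}

We use $\Pd$ and $\Pr$ for this experiment, and $\Pt$ and $\Et$ for the
experiment conditioned on $W$. Since $W$ depends only on the questions,
the auxiliary choices have the same distribution under $\Pt$ and remain
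independent of the questions. In particular, under $\Pt$ the bit $D_J$
is uniform and independent of $(V_T,X^n,Y^n)$. Conditioning on $W$ has
relative entropy at most $K$, so the chain rule gives
\begin{align}\label{eq:budget}
  \Et\,D\bigl(\Pt_{M|M'}\,\big\|\,\Pd_{M|M'}\bigr)\le K
\end{align}
for any random variables $M,M'$ of the experiment. We define
$a_t,b_t,c_t$ by \eqref{eq:abc}, with $(X,Y):=(X_J,Y_J)$.

The first lemma is a standard step in the Raz--Holenstein argument. It
says that Alice can simulate her side of the conditioned experiment.

\begin{lemma}\label{lem:alice}
  We have $\|\Pt_{X_J}-\mu_X\|\le\sqrt{K/k}$, and
  \begin{align*}
    \bigl\|\Pt_{V_TX^nY_J}-\Pt_{V_TX^n}\,\mu(\cdot|X_J)\bigr\|
    \le\sqrt{K/k}.
  \end{align*}
\end{lemma}
\begin{proof}
  The index $J$ is uniform in $\{1,\dots,n\}$. Superadditivity gives
  $\sum_jD(\Pt_{X_j}\|\mu_X)\le K$, and the first bound follows from
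  Pinsker's inequality and convexity.

  Under $\Pd$, given $(X^n,\Omega)$, the $Y_j$ with $j\notin S$ and
  $D_j=0$ are independent with distributions $\mu(\cdot|X_j)$. So
  \eqref{eq:budget} and superadditivity give
  \begin{align*}
    \Et\sum_{j\notin S:\,D_j=0}
    D\bigl(\Pt_{Y_j|X^n\Omega}\,\big\|\,\mu(\cdot|X_j)\bigr)\le K.
  \end{align*}
  When $D_J=0$, the tuples $(X^n,\Omega,J)$ and $(X^n,\Omega^-)$
  determine each other. This event has probability $\frac12$ and is
  independent of $(X^n,Y^n,\Omega^-)$. Hence
  \begin{align*}
    \Et\,D\bigl(\Pt_{Y_J|X^n\Omega^-}\,\big\|\,\mu(\cdot|X_J)\bigr)\le2K/k.
  \end{align*}
  The variable $V_T$ is computed from $(X^n,\Omega^-)$ and independent
  randomness, so Pinsker's inequality gives the second bound.
\end{proof}

Next we bound the quantity that controls undetected errors in
Corollary~\ref{cor:rounds}.

\begin{lemma}\label{lem:errors}
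  \begin{align*}
    \sum_{t=0}^T\bigl(\Delta_{\theta_t/16}(c_t,a_t)
    +\Delta_{\theta_t/16}(c_t,b_t)\bigr)\le128\,C_0\frac{K\ell}{k\theta}.
  \end{align*}
\end{lemma}
\begin{proof}
  Fix a value $\omega$ of $\Omega$. Under $\Pd$, given $\Omega=\omega$,
  the $U_j$ with $j\notin S$ are independent. Call their distributions
  $\nu^\omega_j$. We apply Lemma~\ref{lem:sharing} to
  $(U_j)_{j\notin S}$ and $(A_i)_{i\in S}$ under $\Pt$ given
  $\Omega=\omega$, with $\gamma=\theta/16$ and $m_0=2K$. By
  \eqref{eq:budget}, the average of $\kappa$ over $\omega$ is at most
  $K$. Since $\ell>\frac12$, we obtain
  \begin{align*}
    \sum_{t=0}^T\;\sum_\omega\frac{\Pt_\Omega(\omega)}{k}\sum_{j\notin S}
    \Delta_{\theta_t/16}\bigl(\Pt_{R_tU_j|\omega},\,
      \Pt_{R_t|\omega}\times\nu^\omega_j\bigr)
    \le16\,C_0\frac{2K\ell+K}{k\theta}\le64\,C_0\frac{K\ell}{k\theta}.
  \end{align*}
  Excess is homogeneous. So the term for $t$ is the excess between two
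  distributions of $(\Omega,J,R_t,U_J)$: the true one under $\Pt$, and
  the one in which $U_J$ is redrawn from $\nu_J^\Omega$. For either
  value of $D_J$, this tuple is a relabeling of $(V_t,X_J,Y_J)$. On the
  part where $D_J=0$, the two distributions are $\frac12c_t$ and
  $\frac12a_t$. On the part where $D_J=1$, they are $\frac12c_t$ and
  $\frac12b_t$. The term for $t$ is therefore
  $\frac12\Delta_{\theta_t/16}(c_t,a_t)+\frac12\Delta_{\theta_t/16}(c_t,b_t)$.
\end{proof}

It remains to say how Bob answers. Suppose he holds a question $y$ and
a value of $V_t$, and let $m\le m_t$. To \emph{answer with $m$ checks},
he draws $\Ybar^n$ from the \emph{unconditioned} distribution
$\Pd_{Y^n|\Omega^-,\,Y_J=y}$, restricted to the event that
\begin{align}\label{eq:checks}
  Q\bigl(X_{L_r},\,Y_{L_r},\,A_{L_r},\,h_b(\Ybar^n)_{L_r}\bigr)
  \quad\text{holds for all }r\le m.
\end{align}
He then outputs $h_b(\Ybar^n)_J$. The first three arguments in
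\eqref{eq:checks} are recorded in $V_t$, so he can do this on his own.

Let $\lambda_m(v,x^n,y)$ be the probability that this output loses on
the questions $(x_J,y)$ against the answer $h_a(x^n)_J$, when Bob's
data are read from the value $v$ of $V_T$. If Bob's distribution is
undefined, he answers arbitrarily and we set $\lambda_m:=1$.

\begin{lemma}\label{lem:bob}
  $\displaystyle\sum_{m=0}^{m_T-1}\Et\,\lambda_m(V_T,X^n,Y_J)\le2K$.
\end{lemma}
\begin{proof}
  Let $S^+:=S\cup\{J\}$, and let
  \begin{align*}
    \Omega^+:=\bigl(S^+,\;(X_i,Y_i)_{i\in S^+},\;
    (\Omega_i)_{i\notin S^+}\bigr).
  \end{align*}
  This variable does not record which element of $S^+$ is $J$. For
  indices $i_1,\dots,i_m$ define
  \begin{align*}
    z(i_1,\dots,i_m):=\Pr[W_{i_1}\land\dots\land W_{i_m}\mid X^n,\Omega^+],
    \qquad z_*:=\Pr[W\mid X^n,\Omega^+].
  \end{align*}
  We have $z(i_1,\dots,i_m)\ge z_*$, and $z_*>0$ with probability $1$
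  under $\Pt$.

  Under $\Pd$, the tuples $X^n$ and $Y^n$ are independent given
  $(\Omega^-,Y_J)$, because one question is fixed in every coordinate.
  So, before he imposes \eqref{eq:checks}, Bob samples from exactly the
  distribution of $Y^n$ given $(X^n,\Omega^+)$. It follows that
  \begin{align}\label{eq:ratio}
    \lambda_m=1-\frac{z(L_1,\dots,L_m,J)}{z(L_1,\dots,L_m)}
    \le\log\frac{z(L_1,\dots,L_m)}{z(L_1,\dots,L_m,J)}.
  \end{align}

  Now work under $\Pt$ and fix $(X^n,\Omega^+)$. Then $J$ is uniform in
  $S^+$, and given $J$, the $L_r$ are independent and uniform in
  $S^+\setminus\{J\}$. Let $L'_1,L'_2,\dots$ be independent and uniform
  in $S^+$. The tuple $(L_1,\dots,L_m,J)$ is distributed as
  $(L'_1,\dots,L'_{m+1})$ conditioned on
  $L'_{m+1}\notin\{L_1',\dots,L_m'\}$. That event has probability at
  least $1-m/(k+1)\ge\frac12$. As the logarithm in \eqref{eq:ratio} is
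  nonnegative for every choice of indices,
  \begin{align*}
    \Et\,\lambda_m\le
    2\,\Et\log\frac{z(L'_1,\dots,L'_m)}{z(L'_1,\dots,L'_{m+1})}.
  \end{align*}
  These bounds telescope, and their sum is at most
  \begin{align*}
    2\,\Et\log\frac1{z_*}\le2\log\Et\frac1{z_*}
    \le2\log\frac1{\Pr[W]}\le2K.
  \end{align*}
  The middle inequality holds because
  $\Pt_{X^n\Omega^+}=z_*\,\Pd_{X^n\Omega^+}/\Pr[W]$.
\end{proof}

We can now assemble the strategy for a single game.

\begin{lemma}\label{lem:single}
  Under the assumptions of this section,
  \begin{align*}
    1-v(\mkG)\le20\,\theta+768\,C_0\frac{K\ell}{k\theta}
    +17\sqrt{\frac Kk}.
  \end{align*}
\end{lemma}
\begin{proof}
  On questions $(x,y)$, the players proceed as follows.
  \begin{enumerate}
  \item They run the procedure of Corollary~\ref{cor:rounds} for
    $V_0,\dots,V_T$, with margins $\theta_0,\dots,\theta_T$.
  \item Alice draws $\Xbar^n$ from $\Pt_{X^n|V_T=\Vbar,\,X_J=x}$ and
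    outputs $h_a(\Xbar^n)_J$, where $J$ is read from $\Vbar$.
  \item If $\tau\ge0$, Bob picks a uniform integer $m$ with
    $m_\tau/2\le m<m_\tau$ and answers with $m$ checks. If $\tau=-1$,
    he answers arbitrarily.
  \end{enumerate}
  A player whose distribution is undefined answers arbitrarily.

  We first analyze this strategy when the questions are drawn with
  probability $\Pt_{X_J}(x)\mu(y|x)$. Then $(\Vbar,\Xbar^n,y)$ has
  distribution $\Pt_{V_TX^n}\,\mu(\cdot|X_J)$. Let $\bar\lambda_t$ be
  the average of $\lambda_m$ over $m_t/2\le m<m_t$, and set
  \begin{align*}
    \Lambda:=8\sum_{t=0}^T\theta_t\bar\lambda_t\in[0,16].
  \end{align*}

  Suppose that $\cF$ does not occur and $\tau=t\ge0$. Then Bob's data
  agree with Alice's, so the players lose with conditional probability
  at most $\bar\lambda_t(\Vbar,\Xbar^n,y)$. Alice draws $\Xbar^n$ from
  $(\Vbar,x)$ with private randomness. Hence the third property in
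  Corollary~\ref{cor:rounds} still holds after conditioning on
  $\Xbar^n$. Given $(\Vbar,\Xbar^n,y)$, the event
  $\lnot\cF\land\tau=t$ thus has probability at most
  $4\theta_{t+1}=8\theta_t$ for $0\le t<T$. For $t=T$ the same bound is
  trivial, since $\theta_T>\frac12$. For $t=-1$ the bound is $4\theta$.
  Altogether,
  \begin{align}\label{eq:loss}
    \Pr[\text{the players lose}]\le
    \Pr[\cF]+4\theta+\E\Lambda(\Vbar,\Xbar^n,y).
  \end{align}

  Corollary~\ref{cor:rounds} and Lemma~\ref{lem:errors} give
  $\Pr[\cF]\le768\,C_0K\ell/(k\theta)$. The ranges $m_t/2\le m<m_t$ are
  disjoint, and $\theta_t/m_t=\theta/(2K)$. So Lemma~\ref{lem:bob}
  gives
  \begin{align*}
    \Et\,\Lambda(V_T,X^n,Y_J)
    \le\frac{8\theta}{K}\sum_{m=0}^{m_T-1}\Et\,\lambda_m\le16\,\theta.
  \end{align*}
  By the second bound of Lemma~\ref{lem:alice}, the last term of
  \eqref{eq:loss} is at most $16\theta+16\sqrt{K/k}$. By the first
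  bound, drawing the questions from $\mu$ instead raises the
  probability of losing by at most $\sqrt{K/k}$. Every strategy loses
  with probability at least $1-v(\mkG)$ under $\mu$, and the lemma
  follows.
\end{proof}

\section{Parallel Repetition Theorem}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
  Exchanging the players if necessary, assume $|\cA|\le|\cB|$, and let
  $\ell:=\log|\cA|>\frac12$. We may assume that $\eps:=1-v>0$ and
  $v(\mkG^n)>0$.

  Consider any strategy for $\mkG^{2k}$ that wins with probability at
  least $e^{-K}$, where $K\ge1$ is an integer. We claim that
  \begin{align}\label{eq:K}
    K\ge\frac{\eps^2k}{122880\,C_0\,\ell}.
  \end{align}
  Put $\theta:=\eps/40$. If $\theta<4K/k$, then $K>\eps k/160$, which
  implies \eqref{eq:K}. Otherwise Lemma~\ref{lem:single} applies and
  gives
  \begin{align*}
    \frac\eps2\le30720\,C_0\frac{K\ell}{k\eps}+17\sqrt{\frac Kk}.
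  \end{align*}
  One of the two terms on the right is at least $\eps/4$. If it is the
  first, we get \eqref{eq:K} directly. If it is the second, we get
  $K\ge\eps^2k/4624$, which is stronger.

  Now let $N\ge1$ and $k:=nN$. Divide the $2k$ coordinates into $2N$
  groups of size $n$, and play an optimal strategy for $\mkG^n$ in each
  group. This wins with probability $v(\mkG^n)^{2N}$, so \eqref{eq:K}
  holds for $K=\lfloor2N\log(1/v(\mkG^n))\rfloor+1$. Dividing by $2N$
  and letting $N\to\infty$, we obtain
  \begin{align*}
    \log\frac1{v(\mkG^n)}\ge\frac{\eps^2n}{245760\,C_0\,\ell}.
  \end{align*}
  This is the theorem, with $c=1/(245760\,C_0)$.
\end{proof}

\appendix
\section{Tightness}\label{app:tight}

Let $r(\eps,s)$ be the largest number $r$ such that
$v(\mkG^n)\le e^{-rn}$ holds for all $n$ and all games of value at most
$1-\eps$ with at most $s$ answers per player.

\begin{corollary}
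  There are absolute constants $c,C,\eps_0>0$ such that, for all
  $s\ge2$ and $0<\eps\le\eps_0$,
  \begin{align*}
    \frac{c\,\eps^2}{\log s}\le r(\eps,s)\le C\eps^2.
  \end{align*}
\end{corollary}
\begin{proof}
  The lower bound is Theorem~\ref{thm:main}. For the upper bound we use
  the following result of Raz \cite{Raz11}. For odd $m\ge3$, the odd
  cycle game $\mkG_m$ has binary answers and value $1-\frac1{2m}$, and
  $v(\mkG_m^n)\ge1-C_2\sqrt n/m$ for an absolute constant $C_2$. Take
  the largest odd $m\le1/(2\eps)$, and $n:=\lfloor(m/2C_2)^2\rfloor$.
  For small $\eps$ we have $n=\Theta(\eps^{-2})$ and
  $v(\mkG_m^n)\ge\frac12$. Hence $r(\eps,s)\le(\log2)/n=O(\eps^2)$.
\end{proof}

Thus the dependence on $\eps$ is settled for every fixed $s$. For
constant $\eps$, the examples of \cite{FV02} show that the dependence
on $s$ is optimal up to a factor $\log\log s$. We have not determined
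$r(\eps,s)$ when $1/\eps$ and $s$ grow together.

\section{A Tail Bound}\label{app:tail}

The proof of Lemma~\ref{lem:sharing} uses a version of Hoeffding's
inequality which retains the probability that a summand is nonzero.

\begin{lemma}\label{lem:tail}
  Let $M\ge2$, and let $\xi_1,\dots,\xi_M$ be independent and
  identically distributed in $[-2,2]$ with mean zero. Then
  \begin{align*}
    \Pr\Bigl[\Bigl|\sum_i\xi_i\Bigr|>M^{3/4}\Bigr]
    \le2M\exp\Bigl(-\frac{(M^{3/4}-2)_+^2}{8M}\Bigr)\Pr[\xi_1\ne0].
  \end{align*}
\end{lemma}
\begin{proof}
  If the event occurs, there is an index $i$ with $\xi_i\ne0$ and
  $|\sum_{i'\ne i}\xi_{i'}|>M^{3/4}-2$. For fixed $i$ these two
  conditions are independent. Hoeffding's inequality \cite{Hoe63}
  states that a sum of at most $M$ independent variables of mean zero
  in $[-2,2]$ has absolute value at least $z\ge0$ with probability at
  most $2e^{-z^2/(8M)}$. A union bound over $i$ finishes the proof.
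\end{proof}

\end{document}
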